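# Symplectic genus, minimal genus and reflections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every class of positive square in a rational or irrational ruled $4$-manifold with $b^-\le 11$ is represented by a connected symplectic surface. Its minimal genus therefore equals its symplectic genus. No condition is placed on the expected dimension of the space of curves in the class. The same holds for the knot surgery manifolds obtained from $E(1)$ and a fibered knot. With any number of blow-ups, we obtain this conclusion for the classes in irrational ruled manifolds whose fiber degree is a power of two, among others. We also obtain it for the homogeneous classes in all sufficiently large blow-ups of the plane.

## §1 Introduction

Let $M$ be a closed oriented $4$-manifold with $b^+(M)=1$ that admits symplectic forms. The minimal genus $m(e)$ of a class $e\in H_2(M;\mathbf Z)$ is the least genus of a connected smoothly embedded surface in that class. B.-H. Li and T.-J. Li [LL1] defined the symplectic genus
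$$\eta(e)=1+\tfrac12\max_\omega\,(e\cdot e+K_\omega\cdot e),$$
where $\omega$ runs over the orientation-compatible symplectic forms that are positive on $e$, and $K_\omega$ is the canonical class. They showed that $\eta(e)\le m(e)$, with equality if $e$ is represented by a connected symplectic surface [LL1, Lemma 3.2]. They also speculated that equality holds for most classes of positive square.

For rational and irrational ruled manifolds, Theorem B of [LL1] produces such a surface when
$$e\cdot e\ge \eta(e)-1. \tag{1.1}$$
This inequality says that curves in the class $e$ have non-negative expected dimension. When it fails, Taubes-Seiberg-Witten theory produces no curve.

The survey [DL] records what else is known. The two genera agree on classes of positive square in $CP^2\#n\overline{CP}^2$ with $n\le9$ [Li], and in $S^2$-bundles over surfaces [LL2]. For $n\ge10$, the results of [Li] concern reduced classes whose multiplicities after the ninth are at most $2$. For blown-up irrational ruled manifolds, Zhao and Gao [ZG] treat some of the classes when there are at most four blow-ups, and [LL3] treats further special families.

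Our first result removes hypothesis (1.1) whenever $b^-\le 11$. For a knot $\mathfrak k$, let $E(1)_{\mathfrak k}$ be the Fintushel-Stern knot surgery manifold [FS].

**Theorem A.** *Let $M$ be a rational or irrational ruled $4$-manifold with $b^-(M)\le 11$, or let $M=E(1)_{\mathfrak k}\#j\overline{CP}^2$ with $\mathfrak k$ fibered and $j\le2$. Then every class of positive square, and every primitive class of square zero, is represented by a connected symplectic surface. For every nonzero class $e$ with $e\cdot e\ge0$,*
$$m(e)=\max\{0,\eta(e)\}.$$

For example, the class $721H-228(E_1+\dots+E_{10})$ in $CP^2\#10\overline{CP}^2$ has square $1$ and minimal genus $60$. Its expected complex dimension is $-58$.

The next two results allow arbitrarily many blow-ups.

**Theorem B.** *Let $M=P\#N\overline{CP}^2$, where $P$ is an $S^2$-bundle over a surface of positive genus. Let $T$ be the fiber class and $E_1,\dots,E_N$ the exceptional classes. Suppose that $e\cdot e\ge0$ and $e\cdot T=2^rq$ with $q$ odd and positive. Suppose also that all but at most ten of the numbers $e\cdot E_i$ are congruent to $0$ or $\pm1$ modulo $q$. Then $e$ is represented by a connected symplectic surface, and $m(e)=\eta(e)$.*

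The congruence condition is empty when $e\cdot T$ is $2^r$ or $3\cdot2^r$.

**Theorem C.** *Let $n\ge10^5$, and let $a,b$ be positive integers with $a^2\ge nb^2$. Then the class $aH-b(E_1+\dots+E_n)$ in $CP^2\#n\overline{CP}^2$ is represented by a connected symplectic surface. Its minimal genus is $\binom{a-1}2-n\binom b2$.*

One would like to have Theorem A for all rational and ruled manifolds. We have neither proved nor disproved this. The remarks closing §3 and §4 say where our arguments stop.

The proofs use the symplectic sum with a ruled manifold, which leaves the diffeomorphism type unchanged up to blow-ups. T.-J. Li and Usher [LU] used this sum to reflect the class of a symplectic form across a surface of negative square and positive genus. Related reflections produce nef classes in the work of Petrakiev [Pe] and Pokora-Szemberg [PS]. We reflect the surfaces themselves. The main new point is Proposition 2.6, which says that a configuration of surfaces and its mirror image can be realized simultaneously. This allows the reflection to be iterated, in the way one repeatedly doubles a right-angled hyperbolic polyhedron. The reflection groups involved are those of Vinberg [V]. Theorem C also uses a symplectic version of Biran's gluing construction [Bi].

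**Convention.** Homology and cohomology are identified by Poincaré duality. The symplectic form for which a class has a symplectic representative may depend on the class.

In §2 we construct configurations of surfaces and their mirror images. In §3 we iterate the reflection and prove Theorem A. Theorems B and C are proved in §4.

## §2. Configurations and their mirror images

We often use the light cone lemma. It says that two nonzero classes in the closure of the same component of the positive cone pair non-negatively, and pair to zero only if they are proportional and have square zero.

For a symplectic canonical class $K$, let $\mathcal E_K$ be the set of classes $E$ of smoothly embedded spheres with $E\cdot E=K\cdot E=-1$. By [LLiu1-2], each of them is represented by an $\omega$-symplectic sphere for every $\omega$ with canonical class $K$. Rational and ruled manifolds are always given the canonical class of the corresponding blown-up complex surface. For an irrational ruled manifold, $\mathcal E_K$ consists of the classes $E_i$ and $T-E_i$ (see [LLiu1]).

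**Definition 2.1.** A *configuration* is a finite list of connected embedded symplectic surfaces such that any two meet transversally and positively and no three have a common point. A finite list of classes is *realized* in $(M,K)$ if it is the list of classes of a configuration for some symplectic form with canonical class $K$.

After a small isotopy the members of a configuration meet orthogonally [Go, Lemma 2.3]. We make such isotopies without comment, and we often use one symbol for a surface and its class.

The first two lemmas are standard in substance; compare [MO].

**Lemma 2.2.** *Let $D_1,\dots,D_l$ be a configuration.*

*1. Let $e=\sum m_iD_i$ with integers $m_i\ge0$, and suppose that $e\cdot D_i\ge0$ for all $i$. If $e\cdot e>0$ or $e$ is primitive, then a surface in the class $e$ can be added to the configuration.*

*2. If $D_1$ has square zero and positive genus, then for every $p\ge1$ a surface in the class $pD_1$ can be added to the configuration.*

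*Proof.* Let $D$ be the union of the $D_i$ with $m_i>0$. On each of these, mark $e\cdot D_i$ points lying on no other member. Around each marked point and each crossing, choose complex coordinates $(z,w)$, tamed by the symplectic form, in which the members are coordinate axes.

Let $f_i$ be a section of a complex line bundle $L_i$ that cuts out $D_i$ transversally and is the defining coordinate in these charts. Put $L=\bigotimes L_i^{m_i}$ and $f=\prod f_i^{m_i}$. In suitable trivializations, $f=w^{m_i}$ near a marked point and $f=z^{m_j}w^{m_i}$ near a crossing.

The degree of $L$ on $D_i$ is $e\cdot D_i$. Hence $L$ has a section $u$ over a neighborhood of $D$ that equals $z$ near the marked points, equals $1$ near the crossings, and has no other zero on $D$. For small $\epsilon>0$ let $\Sigma=\{f=\epsilon u\}$.

In the charts, $\Sigma$ is one of the smooth complex curves $w^{m_i}=\epsilon z$ and $z^{m_j}w^{m_i}=\epsilon$. Along the rest of $D_i$ it consists locally of $m_i$ disjoint sheets, which miss $D_i$ and converge to it in $C^1$ as $\epsilon\to0$. So $\Sigma$ is a closed embedded symplectic surface in the class $e$. It meets the members transversally and positively, away from the crossings.

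A component $Y$ of $\Sigma$ has class $\sum y_iD_i$, where $y_i\ge0$ counts its sheets. Since $Y\cdot D_i\ge0$, we have $Y\cdot Y\ge0$. If there were several components, the light cone lemma would make them proportional and of square zero. Then $e$ would be a non-primitive class of square zero. This proves part 1.

For part 2, the same construction gives the unbranched cover $w^p=\epsilon u$ of $D_1$ in its trivial normal bundle. The cover is connected if we choose $u:D_1\to\mathbf C^*$ to be surjective on fundamental groups. ∎

**Lemma 2.3.** *If all members of a configuration have positive genus, then spheres in any finite set of classes from $\mathcal E_K$ can be added to it.*

*Proof.* Choose a tame almost complex structure $J$ that makes the members holomorphic and is generic on their complement. No simple $J$-sphere lies in the union of the members. So all simple $J$-spheres are regular, and they satisfy $c_1\ge1$.

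A class $E\in\mathcal E_K$ has nonzero genus zero Gromov-Witten invariant, so it has a stable $J$-holomorphic representative. Since $c_1(E)=1$, this is a single simple sphere. It is embedded by the adjunction formula. Finally, finitely many distinct $J$-curves can be perturbed to symplectic surfaces that meet transversally and positively without triple points [LU, Corollary 3.4]. ∎

We next recall the pairwise symplectic sum [Go, Theorem 1.4]. Let $B\subset M$ and $\sigma\subset S$ be members of configurations in two symplectic $4$-manifolds, with equal genera and opposite squares. Rescale the form on $S$ so that their areas agree. Suppose we are given a bijection between the points where other members meet $B$ and the points where other members meet $\sigma$. Choose an area-preserving identification of $B$ with $\sigma$ that induces it.

The sum $M\#_{B=\sigma}S$ is then symplectic. In it, the remaining members are punctured and joined according to the bijection by disjoint symplectic tubes. Nothing changes outside arbitrarily small neighborhoods of $B$ and $\sigma$. If cycles $A\subset M$ and $A^*\subset S$ with $A\cdot B=A^*\cdot\sigma$ are joined in this way, the new canonical class satisfies
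$$K\cdot(A\#A^*)=K_M\cdot A+K_S\cdot A^*+2A\cdot B. \tag{2.1}$$

**Lemma 2.4.** *Suppose that $S$ is an $S^2$-bundle with section $\sigma$, blown up at $N\ge0$ points off $\sigma$. Let $T$ be its fiber class and $E_1,\dots,E_N$ its exceptional classes. Then the sum is diffeomorphic to $M\#N\overline{CP}^2$, its canonical class is $K_M+\sum E_i$, and*
$$[A\#A^*]=A+(A^*\cdot T)B-\sum_i(A^*\cdot E_i)E_i. \tag{2.2}$$

*Proof.* The complement of a neighborhood of $\sigma$ is a blown-up disc bundle with Euler number $B\cdot B$. The gluing map is a map of circle bundles, so it identifies this complement with a blown-up tubular neighborhood of $B$. Under this identification $A$ is itself the join of $A$ with $A\cdot B$ fibers.

The difference $A\#A^*-A$ is therefore a cycle in the blown-up neighborhood. Its coefficients in the basis $B,E_1,\dots,E_N$ are found by intersecting with a fiber and with the $E_i$. This gives (2.2). The canonical class follows from (2.1), applied with $A^*$ a union of fibers or an exceptional sphere. ∎

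**Lemma 2.5.** *Let $g\ge1$.*

*1. For $k=1,2$ there is a symplectic $S^2$-bundle $S_k$ over a surface of genus $g$ with the following properties. It contains a section $\sigma$ of square $k$ and a surface $Z$ in the class $\frac2k\sigma-T$, and these form a configuration. Near the single point of $\sigma\cap Z$ there are tamed complex coordinates in which $\sigma=\{w=0\}$, $Z=\{z=w\}$, and the fibers are $T_t=\{z=t\}$. For small $t$ the fiber $T_t$ is symplectic and meets $Z$ transversally and positively.*

*2. In either $S^2$-bundle over a surface of genus $g$, every finite list made of copies of $T$ and of classes $x$ with $x\cdot T>0$ and $x\cdot x\ge0$ is realized.*

*Proof.* For $k=2$, begin with $CP^1\times CP^1$, its diagonal $\sigma$, and a horizontal sphere $Z$.

For $k=1$, begin with the symmetric square of an elliptic curve, ruled by $\{x,y\}\mapsto x+y$. Let $\sigma$ consist of the pairs $\{0,y\}$. It is a section of square $1$. Let $Z$ consist of the pairs $\{x,x+\tau\}$, where $\tau$ is a fixed point of order two. Then $Z$ is a connected unbranched double cover of the base, and it meets $\sigma$ only at $\{0,\tau\}$. The required coordinates there are $z=x+y-\tau$ and $w=2x$.

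In both cases, raise the genus of the base to $g$ by summing with a product bundle along another fiber, joining $\sigma$ and $Z$ to horizontal surfaces. This proves part 1.

For part 2, put $d=x\cdot T$. In the product bundle, $x$ is a non-negative combination of a horizontal surface and a fiber. In the twisted bundle $S_1$, write $x=\lfloor d/2\rfloor Z+\delta\sigma+jT$ with $\delta\in\{0,1\}$. Then $x\cdot x=d(\delta+2j)$, so $j\ge0$. In either case Lemma 2.2(1) applies, unless $x$ is non-primitive of square zero. In that case we apply it to the primitive class and then use Lemma 2.2(2). This is allowed because a surface of positive degree over the base has positive genus. ∎

For a class $B$ of square $-k$ with $k\in\{1,2\}$, the reflection along $B$ is
$$R_B(x)=x+\tfrac2k(x\cdot B)B.$$
We now come to the main result of this section.

**Proposition 2.6.** *Let $B,A_1,\dots,A_l$ be a configuration in $M$. Suppose that $B$ has positive genus and square $-1$ or $-2$, and that $A_i\cdot A_i\ge-1$ for all $i$. Then, for some symplectic form with the same canonical class, there is a configuration consisting of a surface $A_i'$ in the class $A_i$ for every $i$, and a surface $A_i''$ in the class $R_B(A_i)$ for every $i$ with $A_i\cdot B>0$.*

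*Proof.* Put $k=-B\cdot B$, and take the bundle $S_k$ of Lemma 2.5 over a surface with the genus of $B$.

*Step 1. We make $Z$ coincide with a fiber near $\sigma$.* Choose a smooth non-decreasing function $\chi:[0,\infty)\to[0,1]$ that vanishes exactly on $[0,\rho_0]$ and equals $1$ beyond a small number $\rho_1$. If $\rho_0/\rho_1$ is small, we can make $\rho\chi'(\rho)$ uniformly small. In the chart of Lemma 2.5, replace $Z$ by the graph $z=\chi(|w|)w$. Its tangent planes are uniformly close to complex lines, so it is still symplectic.

Since $Z\cdot Z=0$, the field $\partial_z$ extends to a nowhere vanishing normal field on $Z$. Pushing along it gives disjoint symplectic surfaces $Z_t$ for small real $t$. In the chart they are given by
$$z=t+\chi(|w|)w .$$

The surfaces $Z_t$ and $T_t$ share the disc $\Delta_t=\{z=t,\ |w|\le\rho_0\}$, and each meets $\sigma$ only at the center of this disc. Every other intersection of a surface $Z_t$ with a fiber $T_{t'}$ is transverse and positive. In the chart this holds because $w\mapsto\chi(|w|)w$ is an orientation-preserving local diffeomorphism for $|w|>\rho_0$. Outside the chart it holds because $t$ and $t'$ are small. The number of these intersections is $2/k$ if $t\ne t'$, and $2/k-1$ if $t=t'$.

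*Step 2. We form the sum.* Assign distinct small parameters $t$ to the points where the $A_i$ meet $B$. Sum along $B=\sigma$, joining each $A_i$ to its fibers $T_t$, and call the result $A_i'$. We do this so close to $\sigma$ that $T_t$ and $Z_t$ are affected only in the interior of $\Delta_t$. By Lemma 2.4 the sum is $M$, with the same canonical class, and $A_i'$ has class $A_i$.

Suppose that $p=A_i\cdot B>0$. Form $\tilde A_i$ from $A_i'$ by replacing each of its $p$ pieces $T_t\setminus\Delta_t$ with $Z_t\setminus\Delta_t$. This is a connected embedded symplectic surface, and by (2.2) its class is $A_i+\frac{2p}kB=R_B(A_i)$. Two of these surfaces with different indices $i$ meet transversally and positively.

*Step 3. We separate $\tilde A_i$ from $A_i'$.* They share a compact connected surface $\Omega$, bounded by the $p$ circles $\partial\Delta_t$. By Step 1 they have $2p^2/k-p$ further intersections, all transverse and positive. Their total intersection number is $A_i\cdot A_i+2p^2/k$. So the contribution of $\Omega$ is
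$$A_i\cdot A_i+p\ge0 .$$

Near $\Omega$, the surface $\tilde A_i$ is the graph of a normal field $\xi$ on $A_i'$. This field vanishes on $\Omega$ and equals $\chi(|w|)w\,\partial_z$ on thin collars just outside $\Omega$. The contribution of $\Omega$ is therefore the Euler number of its normal bundle relative to the boundary field $w\,\partial_z$.

Because this number is non-negative and $\Omega$ is connected, $w\,\partial_z$ extends to a normal field $\zeta$ on $\Omega$ whose zeros are all nondegenerate and positive. We place the zeros away from the surfaces with other indices. On the collars we cut $\zeta$ off through non-negative multiples of $w\,\partial_z$. Then $\xi+\epsilon\zeta$ has no zero on the collars, and on $\Omega$ it has the same zeros as $\zeta$.

Let $A_i''$ be obtained from $\tilde A_i$ by replacing $\xi$ with $\xi+\epsilon\zeta$. For small $\epsilon>0$ it is symplectic, and all intersections are transverse and positive. There are no triple points, since $A_i'$ and $A_i''$ are disjoint near the original points of $A_i\cap A_j$. ∎

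## §3. Wall systems

Fix a symplectic canonical class $K$ on $M$ and a component of the positive cone, which we call forward. We call an integral class *admissible* if it lies in the closure of the forward cone and either has positive square or is primitive.

**Definition 3.1.** A *wall system* on $(M,K)$ is a set $\mathcal W$ of classes, together with a forward integral class $h$ of positive square, such that

1. $h\cdot w>0$ for all $w\in\mathcal W$;
2. if $e$ is admissible and $e\cdot w\ge0$ for all $w\in\mathcal W$, then $e$ is realized together with any finite subset of $\mathcal W$.

Taking $e=h$ shows that every finite subset of $\mathcal W$ is realized. In particular, distinct elements of $\mathcal W$ pair non-negatively, and each has a genus given by the adjunction formula.

We first construct a wall system on $X_n=CP^2\#n\overline{CP}^2$ for $2\le n\le11$. Put
$$C=-K=3H-E_1-\dots-E_n .$$
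Let $\mathcal N$ be the set of admissible classes that are non-negative on $C$ and on $\mathcal E_K$. Set
$$\mathcal W_0=\mathcal E_K\cup\{C\}\cup\mathcal N,\qquad h_0=H+C .$$
The region of the forward cone cut out by $\mathcal W_0$ is a $P$-cell of Friedman and Morgan [FM]; see [LL1, §2].

**Lemma 3.2.** *For $2\le n\le11$, the pair $(\mathcal W_0,h_0)$ is a wall system on $X_n$.*

*Proof.* We have $h_0\cdot h_0=16-n>0$ and $h_0\cdot C=12-n>0$. For $E\in\mathcal E_K$ we have $h_0\cdot E=H\cdot E+1>0$. Positivity on $\mathcal N$ follows from the light cone lemma.

We claim that each $e=aH-\sum b_iE_i$ in $\mathcal N$ is a non-negative integral combination of $C$ and classes in $\mathcal E_K$. Consider the group generated by permutations of the $E_i$ and, if $n\ge3$, the reflection along $H-E_1-E_2-E_3$. It is induced by diffeomorphisms and fixes $K$, so it preserves $C$, $\mathcal E_K$ and $\mathcal N$. Choose $e$ in its orbit with $a$ least. We may then assume
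$$b_1\ge\dots\ge b_n\ge0,\qquad a\ge b_1+b_2+b_3,$$
where $b_j=0$ for $j>n$. For $n=2$ the last inequality holds because $H-E_1-E_2\in\mathcal E_K$. Now
$$\begin{aligned}e={}&(a-b_1-b_2-b_3)H+(b_1-b_2)(H-E_1)+(b_2-b_3)(2H-E_1-E_2)\\&+\sum_{j=3}^n(b_j-b_{j+1})(C+E_{j+1}+\dots+E_n).\end{aligned}$$
The classes $H$, $H-E_1$ and $2H-E_1-E_2$ are sums of copies of $E_1$, $E_2$ and $H-E_1-E_2$. This proves the claim.

Blow up $n$ points of a smooth cubic to obtain a symplectic torus in the class $C$. Lemma 2.3 adds any finite set of exceptional spheres. By the claim, Lemma 2.2 then adds any finite list of classes from $\mathcal N$. ∎

**Lemma 3.3.** *Let $M$ be an irrational ruled manifold with $2\le b^-\le11$, or one of the knot surgery manifolds in Theorem A. Put $n=b^-(M)$. There is an isometry $H_2(X_n;\mathbf Z)\cong H_2(M;\mathbf Z)$ that carries $(\mathcal W_0,h_0)$ to a wall system on $M$ in which $C$ has positive genus. In the ruled case it takes $H-E_n$ to the fiber class $T$, and $E_1,\dots,E_{n-1}$ to components of the singular fibers.*

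*Proof.* Consider the ruled case first, with base genus $g$. The class $H-E_n$ lies in $\mathcal N$. So every configuration in the proof of Lemma 3.2 can be chosen to contain an extra sphere $V$ in this class, as well as spheres in the classes $E_1,\dots,E_{n-1}$. After the latter are blown down, $V$ is a fiber of an $S^2$-bundle [Mc].

Sum along $V$ with the product of $S^2$ and a surface of genus $g$. Join each other member to horizontal surfaces, one for each of its intersections with $V$. The result is $M$ with its standard canonical class. The members remain connected and keep their intersection numbers. Their classes are the images of the old ones under the unique isometry that takes $H-E_n$ to $T$ and preserves $E_1,\dots,E_{n-1}$.

For knot surgery we have $9\le n\le11$. Take two smooth fibers of the elliptic surface $E(1)=X_9$. Blow up $n-9$ points on the first to obtain $C$, and call the second $V$. Run the proof of Lemma 3.2 starting from the configuration $C,V$.

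Let $Y$ be the $3$-manifold obtained by zero surgery on $\mathfrak k$. Then $S^1\times Y$ is a symplectic surface bundle over the torus, with symplectic fibers and a symplectic section of square zero. Its sum with $X_n$ along this section and $V$ is $M$, which is homeomorphic to $X_n$ [FS]. We fix the isotopy class of the gluing map and join the other members to fibers.

Joining cycles to fibers preserves intersection numbers, and the two lattices are unimodular of the same rank. So the joined classes generate $H_2(M;\mathbf Z)$. The rim tori are orthogonal to them and hence vanish in homology. Joining therefore defines an isometry that does not depend on the configuration.

In both cases the canonical class is determined by (2.1), and joining does not lower the genus of $C$. ∎

**Lemma 3.4.** *Let $(\mathcal W,h)$ be a wall system. Let $B\in\mathcal W$ have positive genus and square $-1$ or $-2$, and suppose that all other elements of $\mathcal W$ have square at least $-1$. Then*
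$$\mathcal W'=(\mathcal W\setminus\{B\})\cup R_B(\mathcal W\setminus\{B\}),\qquad h'=R_B(h)$$
*is a wall system, and all its elements have square at least $-1$.*

*Proof.* For $w\in\mathcal W\setminus\{B\}$ we have $h'\cdot R_B(w)=h\cdot w>0$. We also have $h'\cdot w\ge h\cdot w>0$, since $h\cdot B>0$ and $B\cdot w\ge0$.

Let $e$ be admissible and non-negative on $\mathcal W'$. Then $e$ and $R_B(e)$ are both admissible and non-negative on $\mathcal W\setminus\{B\}$. One of them, say $e^*$, is also non-negative on $B$.

A finite subset of $\mathcal W'$ lies in $\mathcal V\cup R_B(\mathcal V)$ for some finite $\mathcal V\subset\mathcal W\setminus\{B\}$. Realize $e^*$ together with $B$ and $\mathcal V$, and apply Proposition 2.6. The new configuration contains a surface in the class $e$ and surfaces in all the classes of $\mathcal V\cup R_B(\mathcal V)$. ∎

**Proposition 3.5.** *Let $M$ be one of the manifolds in Lemmas 3.2 and 3.3, with the canonical class $K$ and the wall system $\mathcal W_0$ constructed there. Let $e$ be admissible, with $e\cdot E\ge0$ for all $E$ in the set $\mathcal E_K$ of $M$. Then $e$ is realized together with any finite set of elements of $\mathcal W_0$, each of which has non-negative square or genus zero.*

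*Proof.* If $n\le10$, all elements of $\mathcal W_0$ have square at least $-1$. If $n=11$, the only exception is $C$, which has square $-2$, and we apply Lemma 3.4 with $B=C$. In either case we have a wall system $(\mathcal W,h)$ whose elements all have square at least $-1$.

Suppose that $e\cdot B<0$ for some $B\in\mathcal W$. Since $h\cdot B>0$, the light cone lemma forces $B\cdot B=-1$. The genus of $B$ is positive, for otherwise $B$ would lie in $\mathcal E_K$. Apply Lemma 3.4 to $B$. Then
$$e\cdot h'=e\cdot h+2(h\cdot B)(e\cdot B)<e\cdot h .$$
Both $e\cdot h$ and $e\cdot h'$ are positive integers. So after finitely many steps we reach a wall system on which $e$ is non-negative. Only classes of negative square and positive genus have been removed along the way, and Definition 3.1 gives the conclusion. ∎

*Proof of Theorem A.* Let $e$ have positive square, or be primitive of square zero. We are free to apply orientation-preserving diffeomorphisms. We may also replace $e$ by $-e$, since $-\omega$ is symplectic whenever $\omega$ is.

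In $CP^2$, $S^2\times S^2$ and $X_1$, we can in this way make $e$ a non-negative combination of holomorphic spheres of non-negative square. Lemma 2.2 then applies. The $S^2$-bundles over surfaces of positive genus are covered by Lemma 2.5(2).

In the remaining cases Proposition 3.5 is available, and we may assume that $e$ is admissible. Choose a symplectic form $\omega$ with canonical class $K$ that realizes $h_0$. After perturbing and rescaling it, $[\omega]$ is a forward integral class.

If $e\cdot E<0$ for some $E\in\mathcal E_K$, replace $e$ by $R_E(e)$. This reflection is induced by a diffeomorphism, and it lowers the positive integer $[\omega]\cdot e$. After finitely many steps $e$ is non-negative on $\mathcal E_K$. Proposition 3.5 now gives a connected symplectic representative, so $m(e)=\eta(e)$.

Finally, let $e=pe'$, where $p\ge2$ and $e'$ is primitive of square zero. If the surface representing $e'$ has positive genus, Lemma 2.2(2) represents $e$ by a connected symplectic surface. If it is a sphere, tubing together $p$ parallel copies gives $m(e)=0$, while $\eta(e)=1-p$ by [LL1, Lemma 3.2]. ∎

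The bound $11$ enters through the square of $C$. For $n=12$ this square is $-3$, and the reflection along $C$ is not integral. The classes $C+E_i$ have square $-2$, but they pair negatively with one another, so no two of them lie in a common wall system.

## §4. Manifolds with many blow-ups

Let $M=P\#N\overline{CP}^2$ be irrational ruled. We call $\sigma$ a *section class* if
$$\sigma\cdot T=1,\qquad \sigma\cdot E_i\in\{0,1\}\ \text{ for all } i,\qquad \sigma\cdot\sigma\ge0 .$$

Write $d=e\cdot T$ and $c_i=e\cdot E_i$. The reflections along $E_i$ and $T-E_i$ are induced by diffeomorphisms. They fix $d$ and replace $c_i$ by $-c_i$ and $2d-c_i$ respectively. So in Theorem B we may assume $0\le c_i\le d$. The theorem then follows from a stronger statement that is suited to induction.

**Theorem B′.** *Let $e$ satisfy the hypotheses of Theorem B, with $0\le c_i\le d$ for all $i$. Then for every section class $\sigma$ the pair $e,\sigma$ is realized.*

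*Proof.* The case $N=0$ is Lemma 2.5(2), so assume $N\ge1$. Replacing $E_i$ by $T-E_i$ gives another description of $M$ as a blown-up bundle. It has the same fiber class, canonical class and section classes, and $c_i$ is replaced by $d-c_i$. We may therefore assume $c_i\le d/2$ for all $i$. We argue by induction on the exponent $r$ in $d=2^rq$, for all base genera at once.

*The case $r=0$.* Put $N_0=\min\{N,10\}$. By the congruence hypothesis we can number the $E_i$ so that $c_i\in\{0,1\}$ for $i>N_0$. Let $\bar e$ and $\bar\sigma$ be the orthogonal projections of $e$ and $\sigma$ to the homology of $P\#N_0\overline{CP}^2$. Both have non-negative square.

Under the isometry of Lemma 3.3, $\bar\sigma$ corresponds to a class in $X_{N_0+1}$. For a suitable choice of blown-up points this is the class of a holomorphic section of the ruling, which is a sphere of non-negative square. It is therefore non-negative on $C$ and on all exceptional classes [LL1, Lemma 4.4], so it lies in $\mathcal N$.

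Proposition 3.5 now realizes the pair $\bar e,\bar\sigma$. If $\bar e$ is non-primitive of square zero, we apply it to the primitive class and then use Lemma 2.2(2).

For each $i>N_0$, blow up a new point. Choose it on the first surface exactly when $c_i=1$, and on the second exactly when $\sigma\cdot E_i=1$. The number of points required to lie on both is $\bar e\cdot\bar\sigma-e\cdot\sigma$. There are enough intersection points, because $e\cdot\sigma\ge0$ by the light cone lemma. The proper transforms realize $e,\sigma$.

*The case $r>0$.* Write $d=2d'$. Let $Z\in H_2(P;\mathbf Z)$ be the class with $Z\cdot T=2$ and $Z\cdot Z=0$. Then
$$e=d'Z+sT-\sum_ic_iE_i,\qquad \sigma=\sigma_0-\sum_{i\in I}E_i,$$
for an integer $s$, a class $\sigma_0\in H_2(P;\mathbf Z)$ and a set of indices $I$. From $e\cdot e=4d's-\sum c_i^2$ we get $s\ge0$. From $Z=2\sigma_0-(\sigma_0\cdot\sigma_0)T$ we get
$$\sigma_0\cdot Z=\sigma_0\cdot\sigma_0=|I|+\sigma\cdot\sigma. \tag{4.1}$$
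By Lemma 2.5(2), there is a configuration in $P$ consisting of $Z$, $\sigma_0$ and $s$ disjoint spheres in the class $T$. The surface $Z$ has positive genus.

Let $S=(Z\times S^2)\#N\overline{CP}^2$, with horizontal class $U'$, fiber class $T'$ and exceptional classes $E_i$. Put
$$e'=d'U'+2sT'-\sum_ic_iE_i .$$
Then $e'\cdot e'=e\cdot e$, $e'\cdot T'=d'$ and $0\le c_i\le d'$. By induction the pair $e',U'$ is realized. Both surfaces have positive genus, so Lemma 2.3 adds spheres in all the classes $E_i$ and $T'-E_i$. Lemma 2.2 then adds any number of spheres in the class $T'$.

The spheres $E_i$ miss $U'$, and blowing them down gives a minimal irrational ruled manifold. For a tame almost complex structure that makes $U'$ holomorphic, this manifold is fibered by holomorphic spheres in the class $T'$ [Mc]. By positivity of intersections, $U'$ is a section. So Lemma 2.4 applies to the sum $P\#_{Z=U'}S$, and identifies it with $M$ carrying its standard canonical class.

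The $s$ spheres in $P$ meet $Z$ in $2s=e'\cdot U'$ points. Join them to $e'$. Join $\sigma_0$ to the spheres $T'-E_i$ for $i\in I$ and to $\sigma\cdot\sigma$ spheres in the class $T'$, as (4.1) permits. Discard the unused members. We obtain a configuration of two connected surfaces, and by (2.2) their classes are $e$ and $\sigma$. ∎

For Theorem C we gather the $n$ points into eleven groups, each containing a square number of points.

**Lemma 4.1.** *Every integer $n\ge10^5$ can be written as $k_1^2+\dots+k_{11}^2$, with integers $k_1\ge\dots\ge k_{11}\ge1$ such that $k_1+k_2+k_3\le\sqrt n$ and $\sum k_i>3\sqrt n$.*

*Proof.* Let $s_j$ be the sum of the squares of eleven non-negative integers that have total $j$ and differ by at most one. With $u=\lfloor j/11\rfloor$ we have $s_{j+1}-s_j=2u+1$.

Take the largest $j$ such that $s_j\le n$ and $s_j\equiv n\pmod 2$. Then $n<s_{j+2}$, so
$$n-s_j<4u+4,\qquad 11u^2\le n<11(u+2)^2 .$$
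In particular $u\ge94$. By Lagrange's theorem we can write $n-s_j=2(v_1^2+\dots+v_4^2)$ with integers $v_i\ge0$.

Among the eleven integers choose four disjoint pairs of equal ones. Replace the $i$-th pair $(x,x)$ by $(x+v_i,x-v_i)$. The new integers are positive, and their squares add up to $n$. Any three of them have sum at most
$$3(u+1)+\sqrt{6u+6}\le3.3\,u<\sqrt n .$$
Their total is $j\ge11u>3\sqrt{11}\,(u+2)>3\sqrt n$. ∎

*Proof of Theorem C.* With the $k_i$ of Lemma 4.1, put
$$\bar e=aH-\sum_{i=1}^{11}bk_iE_i\in H_2(X_{11};\mathbf Z).$$
Its square is $a^2-nb^2\ge0$. Since $a\ge b(k_1+k_2+k_3)$, it is a reduced class, so it is non-negative on $\mathcal E_K$ [LL1, Lemma 3.4].

By Proposition 3.5, $\bar e$ is realized together with $E_1,\dots,E_{11}$. If $\bar e$ is non-primitive of square zero, we use Lemma 2.2(2) as before. This is possible because then $K\cdot\bar e=b(\sum k_i-3\sqrt n)>0$, so the primitive class has positive genus.

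For each $i$, let $S$ be the plane blown up at the $k_i^2$ base points of a general pencil of curves of degree $k_i$. Regard it as ruled by the lines through one base point. A general line is then a section of square $1$, and $b$ general members of the pencil are disjoint curves that meet it in $bk_i=\bar e\cdot E_i$ points altogether.

Sum along $E_i$ and this line, joining $\bar e$ to the $b$ curves. By (2.2), the term $-bk_iE_i$ in the class is replaced by $-b$ times the sum of $E_i$ and $k_i^2-1$ new exceptional classes. The surface stays connected. After doing this for all $i$, we have a connected symplectic surface in $X_n$ in the class $aH-b(E_1+\dots+E_n)$. Its genus is given by the adjunction formula. ∎

The halving step in Theorem B′ preserves the square of the class, which is why it reaches classes of square zero. We do not know a square-preserving step for odd fiber degree. Such a step would extend Theorem A to all irrational ruled manifolds.

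## References

[Bi] P. Biran, Constructing new ample divisors out of old ones, Duke Math. J. 98 (1999), 113-135.

[DL] J. G. Dorfmeister and T.-J. Li, The minimal genus problem, arXiv:2303.03257.

[FM] R. Friedman and J. Morgan, On the diffeomorphism types of certain algebraic surfaces I, J. Differential Geom. 27 (1988), 297-369.

[FS] R. Fintushel and R. Stern, Knots, links, and 4-manifolds, Invent. Math. 134 (1998), 363-400.

[Go] R. Gompf, A new construction of symplectic manifolds, Ann. of Math. 142 (1995), 527-595.

[Li] B.-H. Li, Representing nonnegative homology classes of $CP^2\#n\overline{CP}^2$ by minimal genus smooth embeddings, Trans. Amer. Math. Soc. 352 (2000), 4155-4169.

[LL1] B.-H. Li and T.-J. Li, Symplectic genus, minimal genus and diffeomorphisms, Asian J. Math. 6 (2002), 123-144; arXiv:math/0108227.

[LL2] B.-H. Li and T.-J. Li, Minimal genus embeddings in $S^2$-bundles over surfaces, Math. Res. Lett. 4 (1997), 379-394.

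[LL3] B.-H. Li and T.-J. Li, Circle-sum and minimal genus surfaces in ruled 4-manifolds, Proc. Amer. Math. Soc. 135 (2007), 3745-3753.

[LLiu1] T.-J. Li and A.-K. Liu, Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$, J. Differential Geom. 58 (2001), 331-370.

[LLiu2] T.-J. Li and A.-K. Liu, Symplectic structure on ruled surfaces and a generalized adjunction formula, Math. Res. Lett. 2 (1995), 453-471.

[LU] T.-J. Li and M. Usher, Symplectic forms and surfaces of negative square, J. Symplectic Geom. 4 (2006), 71-91.

[Mc] D. McDuff, The structure of rational and ruled symplectic 4-manifolds, J. Amer. Math. Soc. 3 (1990), 679-712.

[MO] D. McDuff and E. Opshtein, Nongeneric $J$-holomorphic curves and singular inflation, Algebr. Geom. Topol. 15 (2015), 231-286.

[Pe] I. Petrakiev, Homogeneous interpolation and some continued fractions, Trans. Amer. Math. Soc. Ser. B 1 (2014), 23-44.

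[PS] P. Pokora and T. Szemberg, Lifting negative curves from finite fields and Seshadri constants at ten points, arXiv:2610.06225.

[V] E. B. Vinberg, On groups of unit elements of certain quadratic forms, Math. USSR Sbornik 16 (1972), 17-35.

[ZG] X. Zhao and H. Gao, The minimal genus problem in ruled manifolds, J. Knot Theory Ramifications 17 (2008), 471-482.
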